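\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{const}[thm]{Construction}
\newtheorem{remark}[thm]{Remark}
\newtheorem{warn}[thm]{Warning}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
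\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PDiv}{\mathrm{PDiv}}
\newcommand{\LocSys}{\mathrm{LocSys}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator*{\colim}{colim}

\title{The $K(n)$-Local Sphere and the Moduli of\\ Oriented $p$-Divisible Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for $p>n$ the $K(n)$-local sphere is the ring of functions on the entire moduli stack of oriented $p$-divisible groups of height $n$. That is, it is the limit of all $p$-complete commutative ring spectra carrying such a group, whether or not they are $K(n)$-local. Adding a constant summand to the group then gives ring maps $\Sph_{K(n)}\to\Sph_{K(t)}$ for $0<t<n$, which shift higher semiadditive cardinalities by free loops. It also identifies $L_{K(t)}\Sph_{K(n)}$ with the ring of continuous cochains on $B\GL_{n-t}(\ZZ_p)$. The main step is a Serre duality theorem for the stack of one-dimensional $p$-divisible groups in characteristic $p$.
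\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Universal Case of Character Theory}

We fix an odd prime $p$ and a height $n\ge2$. All categories are $\infty$-categories, and commutative ring spectra are $\mathbb{E}_\infty$-rings.

The character map of Hopkins--Kuhn--Ravenel \cite{HKR}, Stapleton \cite{Sta} and Lurie \cite{Ell3}
\[
E_n^X\longrightarrow C_t^{L_p^{n-t}X}
\]
compares the height $n$ cohomology of a $\pi$-finite space $X$ with the height $t$ cohomology of $L_p^{n-t}X=\mathrm{Map}(B\ZZ_p^{n-t},X)$. Ben-Moshe \cite{BM} proved that it is coherently compatible with higher semiadditive integration. The Lubin--Tate spectrum $E_n$ and the splitting algebra $C_t$ are large extensions of the local spheres $\Sph_{K(n)}$ and $\Sph_{K(t)}$, and he asked whether the theory can be descended to the spheres themselves \cite[\S1.4.2]{BM}. Already for $X$ a point, this is the problem of relating $\Sph_{K(n)}$ to lower heights, which is also the subject of Hopkins' chromatic splitting conjecture.

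Lurie's construction uses only one feature of $E_n$, namely that it carries an oriented $p$-divisible group of height $n$. This suggests passing to the universal case. Let $\PDiv_n$ be the category of pairs $(A,\bG)$, where $A$ is a $p$-complete commutative ring spectrum and $\bG$ is an oriented $p$-divisible group of height $n$ over $A$. The ring of functions on the moduli stack of such groups is
\[
\Sph_{[n]}:=\lim_{(A,\bG)\in\PDiv_n}A.
\]
The stack has a single closed point, where $\bG$ is connected. Restricting to its formal neighborhood, that is, to $K(n)$-local rings $A$, gives a map $\Sph_{[n]}\to\Sph_{K(n)}$.

Most of the rings in the limit are far from being $K(n)$-local. For example, $KU_p$ with the group $\mu_{p^\infty}\oplus(\QQ_p/\ZZ_p)^{n-1}$ is an object of $\PDiv_n$, and it is $K(n)$-acyclic. Our main result is that every function on the formal neighborhood nevertheless extends uniquely to the whole stack.

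\begin{theorem}[Theorem \ref{main}]\label{A}
If $p>n$, then the map $\Sph_{[n]}\to\Sph_{K(n)}$ is an isomorphism. More generally, for every spectrum $Y$ we have
\[
(Y\otimes\Sph_{K(n)})^\wedge_p\ \simeq\lim_{(A,\bG)\in\PDiv_n}(Y\otimes A)^\wedge_p .
\]
\end{theorem}

Thus an oriented $p$-divisible group of height $n<p$ makes its base a commutative $\Sph_{K(n)}$-algebra, and $\Sph_{K(n)}$ is universal with this property. For instance, the $p$-divisible group of the universal oriented elliptic curve makes $\mathrm{TMF}^\wedge_p$ a commutative $\Sph_{K(2)}$-algebra for every odd $p$. Taking $Y=L_{n-1}\Sph$ describes the $p$-completion of $L_{n-1}\Sph_{K(n)}$, the overlap in the chromatic fracture square, as the ring of functions on the complement of the closed point.

\subsection{Transchromatic Descent}

The rings $\Sph_{[n]}$ are related to each other for a formal reason: adding $(\QQ_p/\ZZ_p)^{n-t}$ is a functor $\PDiv_t\to\PDiv_n$, whose natural automorphisms include $\GL_{n-t}(\ZZ_p)$. Theorem \ref{A} transports this structure to the local spheres.

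\begin{theorem}[Theorems \ref{split} and \ref{char}]\label{B}
Let $0<t<n<p$. There is a canonical map of commutative ring spectra $\rho\colon\Sph_{K(n)}\to\Sph_{K(t)}$ with the following properties.
\begin{enumerate}
\item It refines to an isomorphism of commutative ring spectra
\[
L_{K(t)}\Sph_{K(n)}\simeq\Sph_{K(t)}^{B\GL_{n-t}(\ZZ_p)},
\]
where the right-hand side denotes continuous cochains.
\item For every $\pi$-finite space $X$, the higher semiadditive cardinalities satisfy
\[
\rho\big(|X|_{\Sph_{K(n)}}\big)=|L_p^{n-t}X|_{\Sph_{K(t)}}.
\]
\end{enumerate}
\end{theorem}

In particular, the unit $\Sph_{K(t)}\to L_{K(t)}\Sph_{K(n)}$ has a multiplicative retraction. For $t=n-1$ we get
\[
L_{K(n-1)}\Sph_{K(n)}\simeq\Sph_{K(n-1)}\oplus\Sigma^{-1}\Sph_{K(n-1)},
\]
which is the splitting predicted by Hopkins in coheight one, for all $p>n$.

\subsection{Serre Duality}

Let $\cM$ be the classical stack of $p$-divisible groups of height $n$ and dimension $1$ over $\FF_p$. It is neither separated nor of finite type. We show that its coherent cohomology nevertheless behaves like that of a smooth proper variety of dimension $D=n^2+n-1$. The canonical bundle is
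\[
\cK=\det(\omega_G\otimes\omega_{G^\vee}),
\]
where $G$ is the universal group.

\begin{theorem}[Theorem \ref{serre}]\label{C}
For every perfect complex $V$ on $\cM$ there are perfect pairings of finite-dimensional vector spaces
\[
H^i(\cM,V^\vee\otimes\cK)\times H_c^{D-i}(\cM,V)\longrightarrow\FF_p .
\]
\end{theorem}

Here $H_c$ is ordinary cohomology if $p>n+1$. At smaller primes the automorphism groups contain $p$-torsion, and $H_c$ is a variant which treats finite groups homologically (Construction \ref{gammac}).

Theorem \ref{A} follows from Theorem \ref{C} in this way. The ring $\Sph_{[n]}$ is $K(n)$-local if it is complete with respect to each $v_t$ with $t<n$. Duality exchanges the limit along $v_t$ with the colimit along $v_t$. Hence the failure of completeness is dual to the cohomology of the height $t$ stratum, twisted by $\cK$. This stratum is the classifying stack of an explicit group scheme containing $\GL_{n-t}(\ZZ_p)$, which acts on $\cK$ through the determinant. A count of weights shows that the twisted cohomology vanishes when $p>n$.

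To prove Theorem \ref{C}, we pass to characteristic zero. By the Scholze--Weinstein classification \cite{SW}, the generic fiber of the stack is $[\PP^{n-1}/\GL_n(\ZZ_p)]$. This satisfies Poincar\'e duality with $\cO^+/p$-coefficients, by Mann \cite{Man} and Hansen--Mann \cite{HM}. It follows that Serre duality holds on $\cM$ for all multiples of the algebra of nearby cycles. The unit of this algebra is locally split, and a descent argument gives duality for every perfect complex.

\subsection{Relation to Other Work}

\subsubsection{Chromatic Splitting}

Hopkins' conjecture is recorded in \cite{Hov}. Barthel--Schlank--Stapleton--Weinstein \cite{BSSW} proved its rational form by comparing the Lubin--Tate and Drinfeld towers, which is how $\GL_n(\ZZ_p)$ enters their calculation. Barthel--Mann--Ray--Schlank--Senger--Weinstein--Zhou \cite{Coh1} constructed a retraction of $\Sph_{K(n-1)}^{B\ZZ_p}\to L_{K(n-1)}\Sph_{K(n)}$ when $p-1\nmid n-1$, and showed that this map is an isomorphism for $n=2$. They state a conjecture which implies that it is an isomorphism for all $p>n$. Theorem \ref{B} identifies the two rings in exactly this range.

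For $p>n+1$, the preprint \cite{OAI1} constructs a filtration of $L_{n-1}\Sph_{K(n)}$ whose layers are the summands predicted by Hopkins. In that range it therefore already determines the cells of $L_{K(t)}\Sph_{K(n)}$. The predicted wedge decomposition of $L_{n-1}\Sph_{K(n)}$ is false at height three \cite{OAI2}. Theorem \ref{A} gives a description of a different kind, which includes the multiplication and the gluing between heights.

The description of $\Sph_{K(n)}$ by a formal neighborhood is due to Morava and Devinatz--Hopkins \cite{DH}; see Gregoric \cite{Gre} for a version in spectral algebraic geometry. Ragimov \cite{Rag} studies the descent of characters from a different angle, through universal characters of higher commutative monoids.

\subsubsection{Duality}

The local calculation of nearby cycles and its trace map go back to Faltings \cite{Fal}, and we use them in the form given by Bhatt--Morrow--Scholze \cite{BMS}. Zavyalov \cite{Zav}, following a strategy of Gabber, deduced Poincar\'e duality on a rigid space from coherent duality on its formal models. We use the same local self-duality in the opposite direction.

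\subsubsection{Small Primes}

For odd $p\le n$ we show that the algebraic statement underlying Theorem \ref{A} is false (Theorem \ref{formal}). We do not analyze the resulting spectral sequence, so we make no topological claim in that range. We do not treat $p=2$.

\subsection{Organization}

Section \ref{s2} describes a flat cover and the strata of the classical stack, and bounds its cohomological dimension. Section \ref{s3} proves Theorem \ref{C}. Section \ref{s4} deduces Theorem \ref{A}. Section \ref{s5} combines it with the parameterized formalism of \cite{BM} to prove Theorem \ref{B}.

\section{The Stack of $p$-Divisible Groups}\label{s2}

\begin{notn}
Put $d=n-1$, $D=n^2+d$ and $k=\overline{\FF}_p$. Let $\fM$ be the fpqc stack of $p$-divisible groups $G$ of height $n$ and dimension $1$ over rings in which $p$ is nilpotent. Let $\cM$ be its reduction modulo $p$, and let $\omega=\omega_G$. Complexes are graded cohomologically.
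\end{notn}

\subsection{The Lubin--Tate Cover}

Let $R=W(\FF_{p^n})[[u_1,\dots,u_d]]$ be the Lubin--Tate ring of the Honda group. We give it the \emph{$p$-adic} topology. The universal deformation defines a map $\Spf R\to\fM$.

\begin{lem}\label{cover}
For every map $\Spec A\to\fM$, the fiber product $\Spec A\times_\fM\Spf R$ is the spectrum of a faithfully flat $A$-algebra $B$. Moreover, $B$ is a filtered colimit of smooth $A$-algebras and $\Omega^1_{B/A}=0$. In particular $L_{B/A}=0$, and if $pA=0$ then the relative Frobenius of $B$ over $A$ is an isomorphism.
\end{lem}

\begin{proof}
Suppose that $p^eA=0$. Let $\mathrm{BT}_r$ be the stack over $\ZZ/p^e$ of truncated Barsotti--Tate groups of level $r$, height $n$ and dimension $1$. It is a smooth algebraic stack of finite type with affine diagonal, and $\Spec R/p^e\to\mathrm{BT}_r$ is versal at the closed point; see \cite[4.4, 4.8]{Ill} and \cite[\S1]{Lau}.

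This map is regular. Indeed, after a finite extension of the residue field, versality identifies a power series ring over $R/p^e$ with a completed local ring of a smooth chart, and the chart is excellent. The map is also surjective. Over an algebraically closed field a point of $\mathrm{BT}_r$ is determined by the height of its connected part, and all heights $1,\dots,n$ occur on $\Spec R/p$.

Let $B_r$ be the base change of this map to $A$. The map $\Spec A\to\mathrm{BT}_r$ is defined over a finitely generated subring. By Popescu's theorem, $B_r$ is therefore a filtered colimit of smooth $A$-algebras, and it is faithfully flat. The same holds for $B=\colim_rB_r$.

An $A$-linear derivation of $B$ is a deformation, along a split square-zero extension, of a map $x\colon R\to B$ together with an isomorphism between the two $p$-divisible groups on $B$. The Kodaira--Spencer map of $R$ is an isomorphism, so the deformation of $x$ is trivial. The deformation of the isomorphism is then trivial by rigidity of homomorphisms of $p$-divisible groups. Thus $\Omega^1_{B/A}=0$, and $L_{B/A}=\Omega^1_{B/A}$ by ind-smoothness.

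Finally, for a smooth algebra in characteristic $p$, the relative Frobenius is an isomorphism onto the kernel of the de Rham differential. This passes to filtered colimits, and for $B$ the kernel is everything.
\end{proof}

Let $\Spf R^\bullet$ be the \v{C}ech nerve of $\Spf R\to\fM$. Each $R^j$ is $p$-complete and $p$-torsion free. The cohomology of a quasi-coherent sheaf $\cF$ is computed by $\Tot\cF(R^\bullet)$.

By Lemma \ref{cover}, the modules of $p$-completed differentials $\widehat\Omega^1_{R^\bullet}$ form a vector bundle of rank $d$ on $\fM$. The Kodaira--Spencer map identifies it with $\omega_G\otimes\omega_{G^\vee}$. We denote its determinant by $\cK$.

\subsection{The Height Strata}

For $1\le t\le n$, let $\cM_{\ge t}\subset\cM$ be the locus where the formal group has height at least $t$. On the cover it is cut out by the regular ideal $I_t=(p,u_1,\dots,u_{t-1})$. It carries the Hasse invariant $v_t$, a section of $\omega^{p^t-1}$, whose zero locus is $\cM_{\ge t+1}$ for $t<n$. Let $\cM_t\subset\cM_{\ge t}$ be the locus where $v_t$ is invertible, and let $j_t\colon\cM_t\to\cM$ be the inclusion. This is an affine map.

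Put $m=n-t$, and let $H_t$ be the connected one-dimensional $p$-divisible group of height $t$ over $k$. On $\cM_t$ the group $G$ is an extension of an \'etale group by a connected one \cite[II.4.9]{Mes}. Both become constant on a pro-\'etale cover, and the extension splits on an fpqc cover. Hence $\cM_t\otimes k$ is the classifying stack of
\[
P_t=\underline{\Aut}\big(H_t\oplus(\QQ_p/\ZZ_p)^m\big)=U_t\rtimes\big(S_t\times\GL_m(\ZZ_p)\big).
\]
Here $U_t=\Hom(\ZZ_p^m,T_pH_t)$, and $S_t=\Aut(H_t)$ is the group of units in the maximal order of the division algebra of invariant $1/t$.

\begin{lem}\label{strata}
\begin{enumerate}
\item The group scheme $U_t$ has cohomological dimension $(t-1)m$, and
\[
H^j(U_t,k)=\textstyle\bigwedge^j(k^m\otimes\Lie H_t^\vee),
\]
where $k^m$ is the standard representation of $\GL_m(\ZZ_p)$.
\item On $\cM_t\otimes k$, the bundle $\omega$ is a character of $S_t$, and every smooth character of $S_t$ is a power of it. The bundle $\cK$ is the product of a character of $S_t$ and the determinant of $\GL_m(\ZZ_p)$.
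\end{enumerate}
\end{lem}

\begin{proof}
By Cartier duality, representations of $U_t$ are discrete modules over the ring of functions on $\ZZ_p^m\otimes H_t^\vee$. This ring is a product of power series rings in $(t-1)m$ variables, and the trivial representation is the residue field at the identity. The Koszul complex gives (1).

The character $\omega$ is, up to inversion, the reduction map $S_t\to\FF_{p^t}^\times$, whose kernel is pro-$p$. The bundle $\omega_{G^\vee}$ is an extension of $\omega_{(G^{\text{\'et}})^\vee}=k^m$ by $\omega_{H_t^\vee}$, and $U_t$ acts trivially on both. This gives (2).
\end{proof}

The following is the source of the hypothesis $p>n$.

\begin{prop}\label{weights}
Let $1\le t<n<p$ and $w\in\ZZ$. Then $\RG(\cM_t,\omega^w\otimes\cK)=0$, and restriction is an isomorphism
\[
\RG(\cM_t,\omega^w)\otimes k\simeq\RG\big(S_t\times\GL_m(\ZZ_p),\omega^w\big).
\]
\end{prop}

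\begin{proof}
By Lemma \ref{strata} and the Hochschild--Serre spectral sequence, it suffices to show that $\GL_m(\ZZ_p)$ has no cohomology with coefficients in
\[
M={\det}^a\otimes\textstyle\bigwedge^j\big((k^m)^{\oplus(t-1)}\big),\qquad a\in\{0,1\},\quad(a,j)\ne(0,0).
\]
Every weight of $M$ lies in $[0,t]^m\subset\ZZ^m$, and its coordinates sum to $am+j>0$.

We may restrict to the Iwahori subgroup $I_1\rtimes\Delta$, which has index prime to $p$. Here $I_1$ is pro-$p$ and $\Delta=(\FF_p^\times)^m$. Since $m<p-1$, the group $I_1$ is $p$-saturated \cite[III.3.2.7]{Laz}. Its graded Lie algebra $\mathfrak g$ over $\FF_p$ is isomorphic to $\mathfrak{gl}_m(\FF_p)$ as a representation of $\Delta$. By Lazard's spectral sequence from Lie algebra cohomology to group cohomology (\cite[V.2]{Laz}, \cite{Sor}), the $\Delta$-representation $H^*(I_1,k)$ is a subquotient of $\bigwedge^*\mathfrak g^\vee\otimes k$. The weights of the latter are sums of distinct roots. They lie in $[1-m,m-1]^m$ and their coordinates sum to zero.

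Now filter $M$ by characters of $I_1\rtimes\Delta$. Every character of $\Delta$ in $H^*(I_1,M)$ comes from a nonzero element of $\ZZ^m$ whose coordinates have absolute value at most $t+m-1=n-1<p-1$. Such a character is nontrivial, so $H^*(I_1,M)^\Delta=0$.
\end{proof}

\subsection{Cohomological Dimension}

The groups $P_t$ may contain elements of order $p$. We remove their effect by tensoring with a Steinberg module. This is similar to the use of J.~Smith's complexes in the proof of the smash product theorem.

\begin{lem}\label{W}
There is a nonzero vector bundle $\cW$ on $\cM$ such that $H^i(\cM,\cW\otimes\cF)=0$ for all $i>D$ and all quasi-coherent sheaves $\cF$. If $p>n+1$, we can take $\cW=\cO$.
\end{lem}

\begin{proof}
Consider the vector bundle $\cO(G[p])$, of rank $p^n$. The kernel of the action of $P_t$ on it is
\[
P_t'=pU_t\rtimes\big((1+p\,\mathrm{End}(H_t))\times(1+pM_m(\ZZ_p))\big).
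\]
We have $pU_t\cong U_t$, and the other two factors are uniform pro-$p$ groups because $p$ is odd. So $P_t'$ has cohomological dimension at most $c_t=t^2+m^2+(t-1)m$.

The quotient $P_t/P_t'$ is a finite subgroup scheme of $\GL_{p^n}$ over $k$. Choose $a$ and $b$ such that all these quotients lie in the semidirect product of the $a$-th Frobenius kernel with $\GL_{p^n}(\FF_{p^b})$. The Steinberg module $\mathrm{St}_{a+b}=\mathrm{St}_a\otimes\mathrm{St}_b^{[a]}$ is projective over this semidirect product. Indeed, the first factor is projective over the Frobenius kernel \cite[II.10.2]{Jan}, and the second is a projective module over the finite quotient group.

Let $\cW$ be the bundle associated with $\cO(G[p])$ and $\mathrm{St}_{a+b}$. For every representation $M$ of $P_t$ we have
\[
H^i(P_t,\cW\otimes M)=\big(\cW\otimes H^i(P_t',M)\big)^{P_t/P_t'},
\]
which vanishes for $i>c_t$. If $p>n+1$, then $S_t\times\GL_m(\ZZ_p)$ has no $p$-torsion, and the same vanishing holds with $\cW=\cO$.

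Filter $\cF$ by its local cohomology complexes along the $\cM_{\ge t}$. The $t$-th layer has cohomology sheaves in degrees at most $t-1$. Each of them is a filtered union of finite extensions of sheaves pushed forward along $j_t$. The lemma follows, since $c_t+t-1\le D$.
\end{proof}

\begin{const}\label{gammac}
Let $Z$ be the kernel of the surjection $\cW\otimes\cW^\vee\to\cO$, and let $\cO\to Z[1]$ be the class of this extension. Let $\mathcal P_s$ be the fiber of its tensor power $\cO\to Z^{\otimes s}[s]$. It has a finite filtration with layers $\cW\otimes\cW^\vee\otimes Z^{\otimes i}[i]$ for $0\le i<s$. For a bounded complex $\cF$ we put
\[
\RG_c(\cF)=\colim_s\RG(\cM,\mathcal P_s\otimes\cF),
\]
and we denote its cohomology by $H^*_c(\cM,\cF)$. The following properties are immediate.
\begin{enumerate}
\item[(a)] If $\cF$ lies in degrees $\le a$, then $\RG_c(\cF)$ lies in degrees $\le a+D$.
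\item[(b)] The functor $\RG_c$ commutes with filtered colimits of sheaves.
\item[(c)] There are natural products $\RG(\cG)\otimes\RG_c(\cF)\to\RG_c(\cG\otimes\cF)$.
\item[(d)] If $\RG(\cF\otimes V)$ is bounded above uniformly in the vector bundle $V$, then $\RG_c(\cF)=\RG(\cF)$.
\end{enumerate}
\end{const}

\section{Serre Duality}\label{s3}

\begin{notn}
Let $C$ be a completed algebraic closure of $\QQ_p$, with ring of integers $O$ and maximal ideal $\mathfrak m$. Put $\Lambda=O/p$. Fix compatible roots of unity $\zeta^a$ for $a\in\ZZ[1/p]/\ZZ$, put $\varpi=\zeta^{1/p}-1$, and trivialize all Tate and Breuil--Kisin twists. For an $O$-algebra $A$, let $D(A)^a$ be the quotient of the derived category by the complexes whose cohomology is killed by $\mathfrak m$. In this section, statements about $O$-modules are meant in this almost sense.
\end{notn}

\subsection{The Generic Fiber}

Let $X^j$ be the v-sheaf on perfectoid spaces over $\Spa(C,O)$ given by
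\[
X^j(S,S^+)=\Hom(R^j,S^\circ).
\]
It is important that we use $S^\circ$ here and not $S^+$.

Choose one of the $j+1$ maps $R\to R^j$, and let $z_i\in R^j$ be the image of $1+u_i$. The map $\FF_p[z_1^{\pm1},\dots,z_d^{\pm1}]\to R^j/p$ is flat and its relative Frobenius is an isomorphism. This is clear for $j=0$, and follows in general from Lemma \ref{cover}. Let $R^j_O$ be the $p$-completion of $R^j\otimes_{\ZZ_p}O$. Adjoining all $p$-power roots of the $z_i$ gives
\[
R^j_\infty=\widehat{\bigoplus_a}\,R^j_O\cdot z^a,\qquad a\in\big(\ZZ[1/p]\cap[0,1)\big)^d.
\]
This ring is $p$-torsion free, and Frobenius induces an isomorphism $R^j_\infty/p^{1/p}\to R^j_\infty/p$. So $R^j_\infty[1/p]$ is perfectoid, and its ring of power-bounded elements is almost equal to $R^j_\infty$. With its smallest ring of integral elements over $O$, it defines an affinoid perfectoid $\ZZ_p^d$-torsor over $X^j$. Thus $X^j$ is quasi-compact and quasi-separated, and almost acyclicity of $\cO^+$ on affinoid perfectoids gives
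\begin{equation}\label{koszul}
\RG(X^j,\cO^+)\simeq\RG(\ZZ_p^d,R^j_\infty)\simeq\widehat{\bigoplus_a}\,\Kos\big(R^j_O;\zeta^{a_1}-1,\dots,\zeta^{a_d}-1\big).
\end{equation}
The Koszul complexes lie in degrees $[0,d]$.

Consider the v-stack
\[
\cY=[\PP^d_C/\GL_n(\ZZ_p)].
\]
It classifies $\ZZ_p$-local systems $T$ of rank $n$ with a line subbundle of $T\otimes\cO$. A one-dimensional $p$-divisible group of height $n$ over $S^\circ$ determines such a pair, namely its Tate module and the kernel of the Hodge--Tate map $T\otimes\cO\to\omega_{G^\vee}\otimes\cO$. This defines an augmentation $X^\bullet\to\cY$. By Scholze--Weinstein \cite[Theorem B]{SW}, the construction is an equivalence of groupoids when $S$ is a complete algebraically closed field.

\begin{lem}\label{nerve}
The map $X^0\to\cY$ is a v-cover, and $X^\bullet$ is its \v{C}ech nerve.
\end{lem}

\begin{proof}
The map $X^j\to X^0\times_\cY\cdots\times_\cY X^0$ is a map of quasi-compact quasi-separated v-sheaves. By the Scholze--Weinstein theorem, it is bijective on $(C',C'^+)$-points for algebraically closed $C'$. Hence it is an isomorphism \cite[Lemma 12.5]{ECD}.

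The map $X^0\to\cY$ is quasi-compact, so it is a v-cover if it is surjective on points \cite[Lemma 12.11]{ECD}. A $(C',C'^+)$-point of $\cY$ comes from a $p$-divisible group over $O_{C'}$. By Lemma \ref{cover}, its lifts to $\Spf R$ are classified by a nonzero $p$-complete and $p$-torsion free $O_{C'}$-algebra $B$. The Banach algebra $B[1/p]$ is nonzero, so it maps to a complete algebraically closed field $C''$. Extending the valuation ring $C'^+$ to $C''$ gives the required point of $X^0$.
\end{proof}

\subsection{Local Duality}

\begin{defn}
Let $\cQ=\Tot D(R^\bullet_O/p)^a$ be the category of almost quasi-coherent complexes on $\cM\otimes\Lambda$. Perfect complexes on $\cM$ give objects of $\cQ$ by base change, and we denote these by the same letters. By \eqref{koszul}, the complexes $\RG(X^j,\cO^+/p)$ are compatible with base change. They define a commutative algebra $\cA\in\cQ$, which we call the algebra of \emph{nearby cycles}.
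\end{defn}

The coface maps are flat, so $\cQ$ has a t-structure. Tensoring with $\mathfrak m$ turns an object of its heart into a quasi-coherent sheaf on $\cM$ with almost the same cohomology. Therefore Lemma \ref{W} and Construction \ref{gammac} apply to bounded objects of $\cQ$, with values in $D(\Lambda)^a$.

\begin{prop}\label{local}
\begin{enumerate}
\item The object $\cA$ is dualizable. The fiber $J$ of the unit $\one\to\cA$ has Tor-amplitude in $[1,d+1]$, and $J^\vee$ has Tor-amplitude in $[-d-1,-1]$.
\item There is a map $\tau\colon\cA\to\cK[-d]$ which is surjective on $\mathcal H^d$, with kernel killed by $\varpi$.
\item Multiplication followed by $\tau$ induces an isomorphism $\cA\simeq\cA^\vee\otimes\cK[-d]$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We may check this over $R^0_O/p$. There $\cA$ is the direct sum of the reductions of the Koszul complexes in \eqref{koszul}. For any $\epsilon\in\mathfrak m$, multiplication by $\epsilon$ is null-homotopic on all but finitely many of the summands. So for any complex $M$, the direct sum and the product of the complexes $\Kos^\vee\otimes M$ are almost isomorphic. This shows that $\cA$ is dualizable, and that its dual is the direct sum of the duals. The summand with $a=0$ has zero differential, and the unit is the inclusion of its degree zero term. Hence the cofiber of the unit is a direct sum of complexes of finite free modules in degrees $[0,d]$. The bounds follow.

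(2) Write $H^i=H^i(X^j,\cO^+)$. The summands of \eqref{koszul} with $a\ne0$ have cohomology killed by $\varpi$, and the summand with $a=0$ is an exterior algebra. So $H^1/H^1[\varpi]$ is free of rank $d$, and the cup product identifies its determinant with $H^d/H^d[\varpi]$.

For a map $R^j\to S^\circ$ with $S$ perfectoid, there is a map of completed cotangent complexes $\widehat L_{R^j/\ZZ_p}\to\widehat L_{S^\circ/\ZZ_p}\simeq S^\circ[1]$. These maps assemble into a map
\[
\widehat\Omega^1_{R^j}\otimes_{R^j}R^j_O\longrightarrow H^1,
\]
which is functorial in the ring $R^j$. For the ring of functions on a torus, the same construction is an isomorphism onto $\varpi H^1$ \cite[\S8.2]{BMS}. For $R^j$, both sides are obtained by base change from the torus with coordinates $z_i$, so the same holds.

Since $\varpi H^1\cong H^1/H^1[\varpi]$, we get isomorphisms $H^d/H^d[\varpi]\cong\cK(R^j_O)$. They are independent of the coordinates and compatible with the cosimplicial structure. As $d$ is the top degree, we have $\mathcal H^d(\cA)=H^d/p$. We let $\tau$ be the composite $\cA\to\mathcal H^d(\cA)[-d]\to\cK[-d]$.

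(3) This too may be checked over $R^0_O/p$. The map $\tau$ vanishes on the summands with $a\ne0$. So it pairs the summand $a$ only with the unique summand $a'$ for which $a+a'\in\ZZ^d$. These two summands are the cohomology of the group $\ZZ^d$ with coefficients in dual modules of rank one. Their pairing is perfect by Poincar\'e duality for the real torus $B\ZZ^d$. The description of $\cA^\vee$ in (1) completes the proof.
\end{proof}

Let $\cQ^b\subset\cQ$ be the smallest stable subcategory which contains $\cA$ and the perfect complexes on $\cM$, and is closed under tensor products. Its objects are dualizable and have finite Tor-amplitude. It is closed under duals by Proposition \ref{local}(3).

\subsection{Duality on the Generic Fiber}

For a small v-stack $Y$ over $\Spa(C,O)$, let $\cD(Y)$ be the category of discrete objects in Mann's category of solid almost $\cO^+_Y/p$-modules \cite{Man}. These categories form a v-sheaf, whose value on a totally disconnected space $\Spa(S,S^+)$ is $D(S^+/p)^a=D(S^\circ/p)^a$.

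Put $L=1+pM_n(\ZZ_p)$, $F=\GL_n(\FF_p)$ and $N=n^2+2d=D+d$. Then $\cY'=[\PP^d_C/L]$ is an $F$-torsor over $\cY$.

\begin{thm}[Mann, Hansen--Mann]\label{mann}
The functor $\RG(\cY',-)\colon\cD(\cY')\to D(\Lambda)^a$ has finite cohomological dimension. The top cohomology of $\RG(\cY',\one)$ is $H^N=\Lambda$, with trivial action of $F$. If $\cE$ is dualizable and both $\cE$ and $\cE^\vee$ are bounded, then the cup product and the projection to $H^N$ induce an isomorphism
\[
\RG(\cY',\cE^\vee)[N]\simeq\RHom_\Lambda(\RG(\cY',\cE),\Lambda).
\]
\end{thm}

\begin{proof}
We explain how this is contained in the references. Factor the structure map as $f\colon\cY'\to BL\to\Spa C$. The first map is a $\PP^d$-bundle. By \cite[\S1.2]{Man}, its pushforward has finite cohomological dimension and agrees with its $!$-pushforward, and it is cohomologically smooth of dimension $2d$. By \cite[\S1.3]{HM}, the same holds for the second map, with dimension $n^2$, because $L$ is a Poincar\'e group of that dimension \cite{Laz}. The orientation is an $\FF_p^\times$-valued character of $L$, hence trivial. So $f_!=f_*$ and $f^!\one\simeq\one[N]$, which gives the duality.

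By the primitive comparison theorem \cite{Sch}, we have $\RG(\cY',\one)=\RG_{\text{\'et}}(\cY',\FF_p)\otimes\Lambda$. The top group is $H^{n^2}(L,H^{2d}(\PP^d_C,\FF_p))\otimes\Lambda$. The group $F$ acts on it by the determinant of the coadjoint representation, which is trivial. Duality for $\cE=\one$ shows that the trace map is an isomorphism on this group.
\end{proof}

By Lemma \ref{nerve}, base change along the maps $R^j_O/p\to S^\circ/p$ defines a symmetric monoidal functor
\[
\nu^*\colon\cQ\longrightarrow\Tot\cD(X^\bullet)=\cD(\cY).
\]
For dualizable $\cG$, the projection formula on each $X^j$ gives an isomorphism, compatible with products,
\begin{equation}\label{proj}
\RG(\cM,\cG\otimes\cA)\simeq\RG(\cY,\nu^*\cG)\simeq\RG(\cY',\nu^*\cG)^{hF}.
\end{equation}

\begin{lem}\label{orbits}
For $\cG\in\cQ^b$ there is a natural isomorphism
\[
\RG_c(\cG\otimes\cA)\simeq\RG(\cY',\nu^*\cG)_{hF}.
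\]
Under this isomorphism and \eqref{proj}, the products of Construction \ref{gammac}(c) become the usual products of homotopy fixed points with homotopy orbits.
\end{lem}

\begin{proof}
Put $M_s=\RG(\cY',\nu^*(\mathcal P_s\otimes\cG))$. Since $\cY'$ has finite cohomological dimension, $M_s$ is bounded and $\colim_sM_s=\RG(\cY',\nu^*\cG)$. By \eqref{proj}, we have $\RG_c(\cG\otimes\cA)=\colim_sM_s^{hF}$. The norm maps $(M_s)_{hF}\to M_s^{hF}$ are natural and compatible with products. So it suffices to show that the Tate construction $M_s^{tF}$ vanishes.

By \eqref{proj} and Lemma \ref{W}, the complex $M_s^{hF}$ is bounded. Hence $M_s^{tF}$ has no cohomology in large degrees. Choose a homogeneous system of parameters $x_1,\dots,x_r$ of $H^*(F,\FF_p)$. The tensor product of their cones is a perfect complex of $\FF_p[F]$-modules \cite[Chapter 5]{Ben}. So the iterated cone of $x_1,\dots,x_r$ on $M_s^{tF}$ is zero. A complex which vanishes in large degrees and has an invertible self-map of positive degree is zero. Applying this to $x_r,\dots,x_1$ in turn gives $M_s^{tF}=0$.
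\end{proof}

\subsection{Duality on the Special Fiber}

\begin{lem}\label{trace}
The $\FF_p$-vector space $H^D_c(\cM,\cK)$ is one-dimensional, and $\tau$ induces an isomorphism $H^N_c(\cM,\cA)\to H^D_c(\cM,\cK)\otimes\Lambda$.
\end{lem}

\begin{proof}
By Lemma \ref{orbits} and Theorem \ref{mann}, we have $H_c^N(\cM,\cA)=\Lambda$. By Construction \ref{gammac}(a), this group is $H_c^D(\cM,\mathcal H^d\cA)$, and $H_c^D$ is right exact. So Proposition \ref{local}(2) gives a surjection $\Lambda\to H_c^D(\cM,\cK)\otimes\Lambda$ whose kernel is killed by $\varpi$. Since $p$ is odd, $\varpi$ does not almost kill $\Lambda$, and so the target is nonzero. An almost surjection from $\Lambda$ onto a nonzero free module is an almost isomorphism onto a module of rank one.
\end{proof}

Fix an isomorphism $H^D_c(\cM,\cK)\cong\FF_p$. This is the top cohomology group, so we obtain a trace map $\RG_c(\cK)\to\FF_p[-D]$.

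\begin{thm}\label{serre}
For every perfect complex $V$ on $\cM$, the product and the trace induce an isomorphism
\[
\RG(\cM,V^\vee\otimes\cK)[D]\simeq\Hom_{\FF_p}(\RG_c(V),\FF_p).
\]
Both sides have finite-dimensional cohomology in each degree.
\end{thm}

\begin{proof}
After base change to $\Lambda$, the product and the trace define a natural map
\[
\delta_\cF\colon\RG(\cF^\vee\otimes\cK)[D]\longrightarrow\RHom_\Lambda(\RG_c(\cF),\Lambda),\qquad\cF\in\cQ^b.
\]

\underline{Step 1}: The map $\delta_\cF$ is an isomorphism for $\cF=\cG\otimes\cA$ with $\cG\in\cQ^b$.
By Proposition \ref{local}(3) and \eqref{proj}, its source is $\RG(\cY',\nu^*\cG^\vee)^{hF}[N]$. By Lemma \ref{orbits}, its target is $\RHom_\Lambda(\RG(\cY',\nu^*\cG),\Lambda)^{hF}$. The map is given by the cup product on $\cY'$, followed by $\tau$ and the trace. By Lemma \ref{trace}, the composite of the last two maps is the projection to $H^N$, up to a unit. So $\delta_\cF$ is obtained from the isomorphism of Theorem \ref{mann} by taking homotopy fixed points.

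\underline{Step 2}: The map $\delta_V$ is an isomorphism.
Consider the cofiber sequence $\cA^\vee\to\one\to J^\vee$. The object $\cA^\vee$ is an invertible twist of $\cA$. By Step 1, the cone of $\delta_\cF$ therefore does not change when $\cF$ is replaced by $\cF\otimes J^\vee$. So the cone of $\delta_V$ is the cone of $\delta_\cF$ for $\cF=V\otimes(J^\vee)^{\otimes s}$, for every $s\ge0$.

Suppose that $V$ has Tor-amplitude in $[-c,c]$. By Proposition \ref{local}(1), the complex $\cF^\vee$ lies in degrees $\ge s-c$, and $\cF$ lies in degrees $\le c-s$. By Construction \ref{gammac}(a), both the source and the target of $\delta_\cF$ then lie in degrees $\ge s-c-D$. As $s$ is arbitrary, the cone vanishes.

\underline{Step 3}: We return to $\FF_p$.
Put $M=H^i(\cM,V^\vee\otimes\cK)$ and $M'=H_c^{D-i}(\cM,V)$. On cohomology, $\delta_V$ is the composite
\[
M\otimes\Lambda\longrightarrow\Hom_{\FF_p}(M',\FF_p)\otimes\Lambda\hookrightarrow\Hom_{\FF_p}(M',\Lambda).
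\]
By Step 2 the inclusion is almost surjective. Its image consists of the maps of finite rank. Since $p^{1/2}\Lambda$ has infinite dimension over $\FF_p$, this forces $M'$ to be finite-dimensional. The first map is then an almost isomorphism. It is the base change of the map $M\to\Hom_{\FF_p}(M',\FF_p)$, which is therefore an isomorphism.
\end{proof}

\section{The $K(n)$-Local Sphere}\label{s4}

\subsection{Formal Functions}

Let $\GG_n$ be the extended Morava stabilizer group. Its action on $R$ and on the universal deformation is classified by a cosimplicial map $R^\bullet\to C(\GG_n^\bullet,R)$. Here the cochains are continuous for the topology defined by the maximal ideal $I_n$. Put $I_0=0$, $v_0=p$ and $\cM_{\ge0}=\fM$. For $0\le t\le n$ and $w\in\ZZ$ we obtain maps
\[
\lambda_{t,w}\colon\RG(\cM_{\ge t},\omega^w)\longrightarrow\RG(\GG_n,\pi_{2w}E_n/I_t).
\]

\begin{thm}\label{formal}
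If $p>n$, then every $\lambda_{t,w}$ is an isomorphism. If $p\le n$, then $\lambda_{0,w}$ is not an isomorphism for some $w$.
\end{thm}

\begin{proof}
Let $Q_{t,w}$ be the cone of $\lambda_{t,w}$. We have $Q_{n,w}=0$, because $\Spec\FF_{p^n}\to\cM_n$ is a $\GG_n$-torsor. For $t<n$, put $e=p^t-1$. There are cofiber sequences
\begin{equation}\label{cones}
Q_{t,w-e}\xrightarrow{\ v_t\ }Q_{t,w}\longrightarrow Q_{t+1,w}.
\end{equation}

We first compute the limit of the tower $(Q_{t,w-re})_r$ along $v_t$. The targets of $\lambda_{t,w-re}$ have limit zero, since each term of the cochain complex is $v_t$-complete. For $t=0$ the same holds for the sources. For $t\ge1$, the sources are the cohomology of the perfect complexes $\cF_r=\omega^{w-re}|_{\cM_{\ge t}}$ on $\cM$.

The substack $\cM_{\ge t}$ is regularly embedded in $\cM$ with codimension $t-1$. Its normal bundle is filtered by powers of $\omega$. Hence
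\[
\colim_r\cF_r^\vee\simeq j_{t*}\omega^{w'}[1-t],\qquad w'=-w+\sum_{0<i<t}(p^i-1).
\]
Apply Theorem \ref{serre} to $V=\cF_r^\vee\otimes\cK$ and pass to the limit, using Construction \ref{gammac}(b). This gives
\begin{equation}\label{defect}
\lim_rQ_{t,w-re}\simeq\Hom_{\FF_p}\big(\RG_c(j_{t*}(\omega^{w'}\otimes\cK)),\FF_p\big)[t-D].
\end{equation}

Suppose that $p>n$. For $1\le t<n$, both $t$ and $n-t$ are smaller than $p-1$. So $S_t\times\GL_{n-t}(\ZZ_p)$ has no $p$-torsion, and $\cM_t$ has finite cohomological dimension. By Construction \ref{gammac}(d) and Proposition \ref{weights}, the right-hand side of \eqref{defect} vanishes. We now use descending induction on $t$. If $Q_{t+1,w}=0$ for all $w$, then \eqref{cones} shows that $Q_{t,w}\simeq\lim_rQ_{t,w-re}=0$.

Suppose that $p\le n$, and that $Q_{0,w}=0$ for all $w$. Then all $Q_{t,w}$ vanish by \eqref{cones}. Take $t=n-1$ and extend scalars to $k$. By \eqref{defect} and Lemma \ref{strata}(2), we have $\RG_c(j_{t*}(M\otimes\cK))=0$ for every smooth character $M$ of $S_t$. Taking extensions and filtered colimits, the same holds for every smooth representation $M$ of $S_t$.

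Take $M=C^\infty(S_t,k)$. By Shapiro's lemma and Construction \ref{gammac}(d), we get $\RG(U_t\rtimes\ZZ_p^\times,\cK)=0$. However, $H^{p-2}(U_t,\cK)$ is nonzero because $p-2\le t-1$. The group $\ZZ_p^\times$ acts on it with weight $p-1$, hence trivially. The Hochschild--Serre spectral sequence degenerates, since $\ZZ_p^\times$ has cohomological dimension one. This is a contradiction.
\end{proof}

\begin{remark}
For $t=n-1$, the first possible contribution to \eqref{defect} lies in degree $n$. It comes from $H^{n-2}(U_t,\cK)$, on which $\ZZ_p^\times$ acts with weight $n-1$. These are the degree and the weight of the Heyer--Jacquet module, which was found in \cite{Coh1} by a different method.
\end{remark}

\subsection{The Spectral Lubin--Tate Cover}

A morphism $(A,\bG)\to(A',\bG')$ in $\PDiv_n$ is a map $A\to A'$ together with an isomorphism of oriented groups $\bG_{A'}\simeq\bG'$.

We recall Lurie's construction of $E_n$ \cite[\S\S3, 4, 6]{Ell2}. The Honda group has a universal deformation $\bG^{\mathrm{un}}$ over a connective noetherian commutative ring spectrum $R^{\mathrm{un}}$, with $\pi_0R^{\mathrm{un}}=R$. The ring $E_n$ is the $R^{\mathrm{un}}$-algebra classifying orientations of its identity component. Over $E_n$, the group $\bG^{\mathrm{un}}$ becomes the Quillen $p$-divisible group. We denote the resulting object of $\PDiv_n$ by $\mathbf e$. Thus a map $\mathbf e\to(A,\bG)$ is the same as a map $R^{\mathrm{un}}\to\tau_{\ge0}A$ together with an isomorphism between $\bG$ and the base change of $\bG^{\mathrm{un}}$.

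\begin{lem}\label{spcover}
For every $(A,\bG)\in\PDiv_n$, the coproduct $(A,\bG)\sqcup\mathbf e$ exists. Let $A'$ be its underlying ring, and let $B_r$ be the $\pi_0A/p^r$-algebra of Lemma \ref{cover}. If $M$ is an $A$-module whose homotopy groups are killed by $p^r$, then
\[
\pi_*(M\otimes_AA')\cong\pi_*M\otimes_{\pi_0A/p^r}B_r.
\]
\end{lem}

\begin{proof}
Maps between two finite flat spectral schemes are classified by a Weil restriction, which is affine. The functor of isomorphisms between two $p$-divisible groups is a limit of such functors, so it is affine as well. Let $B$ be the connective algebra over $\tau_{\ge0}A\otimes R^{\mathrm{un}}$ which classifies isomorphisms between $\bG$ and $\bG^{\mathrm{un}}$. By the description of maps out of $\mathbf e$, the coproduct is given by
\[
A'=(A\otimes_{\tau_{\ge0}A}B)^\wedge_p .
\]
Comparing points with values in discrete rings gives $\pi_0B/p^r=B_r$.

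Consider the relative cotangent complex of $\Spec R^{\mathrm{un}}$ over the moduli functor of spectral $p$-divisible groups. Its base change to $R/p$ is almost perfect, because $R/p$ is noetherian and $F$-finite \cite[\S\S3.2--3.4]{Ell2}. It vanishes at the closed point by universality. By Nakayama's lemma it vanishes on all of $R/p$.

Put $A_1=\pi_0A/p$ and $B'=B\otimes_{\tau_{\ge0}A}A_1$, so that $\pi_0B'=B_1$. By the previous paragraph, $L_{B'/A_1}\otimes_{B'}B_1=0$. By Lemma \ref{cover} and the Hochschild--Kostant--Rosenberg theorem, the Hochschild homology of $B_1$ over $A_1$ is $B_1$. Hence the $\mathbb E_\infty$-cotangent complex $L_{B_1/A_1}$ vanishes too. It follows that $L_{B_1/B'}=0$, and so $B'\simeq B_1$ by \cite[Corollary 7.4.3.4]{HA}.

Since $B_1$ is flat over $A_1$, the functor $-\otimes_{\tau_{\ge0}A}B$ takes discrete modules killed by $p$ to discrete modules. The same then holds for discrete modules killed by $p^r$. The functor also preserves connectivity and colimits, so the formula follows from the Postnikov filtration of $M$.
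\end{proof}

Let $E^j$ be the underlying ring of the $(j+1)$-fold coproduct of $\mathbf e$.

\begin{prop}\label{descent}
The rings $E^j$ are even and Landweber exact, and $\pi_{2w}E^\bullet\cong\omega^w(R^\bullet)$. For every spectrum $Y$ we have
\[
\lim_{(A,\bG)\in\PDiv_n}(Y\otimes A)^\wedge_p\simeq\Tot\,(Y\otimes E^\bullet)^\wedge_p .
\]
In particular, the limit exists.
\end{prop}

\begin{proof}
Apply Lemma \ref{spcover} inductively to $M=E^{j-1}/p^r$, and take the limit over $r$. This computes the homotopy groups. Landweber exactness holds because $R^j$ is $p$-torsion free and $R^j/p$ is flat over $R/p$.

For $x=(A,\bG)$, write $\Theta(x)=(Y\otimes A)^\wedge_p$. Lemma \ref{spcover} for $M=Y\otimes A/p$, together with faithfully flat descent, gives $\Theta(x)\simeq\Tot\Theta(x\sqcup\mathbf e^{\sqcup(\bullet+1)})$. For $y=\mathbf e^{\sqcup(j+1)}$, the functor $x\mapsto x\sqcup y$ from $\PDiv_n$ to $(\PDiv_n)_{y/}$ is a left adjoint, so restriction along it preserves limits of diagrams. Its target has the initial object $y$. Hence $\lim_x\Theta(x\sqcup y)\simeq\Theta(y)$. Exchanging the two limits gives the claim.
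\end{proof}

\subsection{The Main Theorem}

Let $\widehat E_n^j=L_{K(n)}E_n^{\otimes(j+1)}$. We have $\pi_{2w}\widehat E_n^\bullet=C(\GG_n^\bullet,\pi_{2w}E_n)$ \cite{DH}. By the Hopkins--Ravenel theorem, the Tot tower of $\widehat E_n^\bullet$ is pro-constant with value $\Sph_{K(n)}$; see \cite[\S10.2]{Mat}. The Quillen $p$-divisible groups make $\widehat E_n^\bullet$ a cosimplicial object of $\PDiv_n$ whose zeroth term is $\mathbf e$. This gives a map $E^\bullet\to\widehat E_n^\bullet$, whose totalization is the map $\Sph_{[n]}\to\Sph_{K(n)}$ of the introduction.

\begin{thm}\label{main}
If $p>n$, then $\Sph_{[n]}\to\Sph_{K(n)}$ is an isomorphism. For every spectrum $Y$, the natural map
\[
(Y\otimes\Sph_{[n]})^\wedge_p\longrightarrow\lim_{(A,\bG)\in\PDiv_n}(Y\otimes A)^\wedge_p
\]
is an isomorphism.
\end{thm}

\begin{proof}
For a $BP_*BP$-comodule $M$, consider the cosimplicial map
\[
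\pi_*E^\bullet\otimes_{BP_*}M\longrightarrow\pi_*\widehat E_n^\bullet\otimes_{BP_*}M .
\]
For $M=BP_*/I_t$ it is a quasi-isomorphism: this is Theorem \ref{formal} for $t\le n$, and both sides vanish for $t>n$. Both sides are exact in $M$ and commute with filtered colimits. By the Landweber filtration theorem \cite{Lan}, the map is a quasi-isomorphism for every $M$.

Taking $M=BP_*Y$, we see that $Y\otimes E^\bullet\to Y\otimes\widehat E_n^\bullet$ is an isomorphism on the $E_2$-pages of the Bousfield--Kan spectral sequences. These converge conditionally, so
\[
\Tot(Y\otimes E^\bullet)\simeq\Tot(Y\otimes\widehat E_n^\bullet)\simeq Y\otimes\Sph_{K(n)},
\]
where the second isomorphism holds by pro-constancy. By Proposition \ref{descent}, the case $Y=\Sph$ is the first claim. The second follows by $p$-completing.
\end{proof}

\section{Transchromatic Descent}\label{s5}

\begin{notn}
Let $0<t<n$ and $m=n-t$. The functor $\bG\mapsto\bG\oplus(\QQ_p/\ZZ_p)^m$ induces a map $\Sph_{[n]}\to\Sph_{[t]}$. For $p>n$, we define
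\[
\rho\colon\Sph_{K(n)}\simeq\Sph_{[n]}\longrightarrow\Sph_{[t]}\longrightarrow\Sph_{K(t)} .
\]
\end{notn}

\subsection{Iterated Localizations}

For a profinite set $T=\lim T_i$ and a $K(t)$-local ring $A$, put $C(T,A)=L_{K(t)}\colim_iA^{T_i}$. The ring of continuous cochains is
\[
\Sph_{K(t)}^{B\GL_m(\ZZ_p)}:=\Tot C(\GL_m(\ZZ_p)^\bullet,\Sph_{K(t)})\simeq\Tot B^\bullet,\qquad B^j=C(\GL_m(\ZZ_p)^j,\widehat E_t^j).
\]
The action of $\GL_m(\ZZ_p)$ on $(\QQ_p/\ZZ_p)^m$ defines an \'etale $p$-divisible group over $B^\bullet$. Its sum with the Quillen $p$-divisible group makes $B^\bullet$ a cosimplicial object of $\PDiv_n$. We obtain a map $\Sph_{[n]}\to\Tot B^\bullet$. For $p>n$, its restriction to the base point of $B\GL_m(\ZZ_p)$ is $\rho$.

\begin{thm}\label{split}
If $p>n$, this map induces an isomorphism of commutative ring spectra
\[
L_{K(t)}\Sph_{K(n)}\simeq\Sph_{K(t)}^{B\GL_{n-t}(\ZZ_p)} .
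\]
\end{thm}

\begin{proof}
Let $Y$ be the $v_t$-telescope of a generalized Moore spectrum of type $t$. The target is $K(t)$-local, so it suffices to show that $\Sph_{[n]}\to\Tot B^\bullet$ becomes an isomorphism after tensoring with $Y$.

Since $Y$ is killed by a power of $p$, Theorem \ref{main} identifies $Y\otimes\Sph_{[n]}$ with $\Tot(Y\otimes E^\bullet)$. On $K(t)$-local spectra, tensoring with $Y$ agrees with tensoring with the finite Moore spectrum. So $Y\otimes\Tot B^\bullet\simeq\Tot(Y\otimes B^\bullet)$. It now suffices to show that both maps of cosimplicial objects of $\PDiv_n$
\[
E^\bullet\longrightarrow E^\bullet\sqcup B^\bullet\longleftarrow B^\bullet
\]
induce isomorphisms on $E_2$-pages after tensoring with $Y$.

All the rings involved are Landweber exact, by Lemma \ref{spcover}. The comodule $BP_*Y$ has a finite filtration whose layers are shifts of $v_t^{-1}BP_*/I_t$. We may therefore replace $BP_*Y$ by $v_t^{-1}BP_*/I_t$. The left-hand complex then computes $\RG(\cM_t,\omega^*)$. The right-hand complex computes the cohomology of $\omega^*$ on the stack $[\Spec\FF_{p^t}/(\GG_t\times\GL_m(\ZZ_p))]$. The middle complex computes the same cohomology using a finer flat cover, so the right-hand map is a quasi-isomorphism. After extending scalars to $k$, the left-hand map is the restriction map of Proposition \ref{weights}, which is an isomorphism.
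\end{proof}

\subsection{Characters and Cardinalities}

For a $\pi$-finite space $X$ and $(A,\bG)\in\PDiv_n$, let $A_\bG^X$ be the tempered cohomology spectrum of \cite{Ell3}. Put
\[
\Sph_{[n]}(X)=\lim_{(A,\bG)\in\PDiv_n}A_\bG^X .
\]

\begin{thm}\label{char}
The spectra $\Sph_{[n]}(X)$ extend to a functor on the category of spans of $\pi$-finite spaces. There are natural transformations of such functors
\[
\Sph_{K(n)}^X\longleftarrow\Sph_{[n]}(X)\longrightarrow\Sph_{K(t)}^{L_p^{n-t}X}.
\]
If $p>n$, then $\rho(|X|_{\Sph_{K(n)}})=|L_p^{n-t}X|_{\Sph_{K(t)}}$ for every $\pi$-finite space $X$.
\end{thm}

\begin{proof}
We work with categories parameterized over $\pi$-finite spaces, as in \cite{BM}. By \cite[\S4]{BM}, the tempered local systems $\LocSys_\bG$ form a diagram on $\PDiv_n$ of semiadditive parameterized categories and semiadditive maps. Let $\mathcal C_n$ be its limit, formed in a larger universe. Semiadditive parameterized categories are the $2$-functors out of a fixed $2$-category \cite[\S2.3.2]{BM}, so their limits are computed pointwise. Thus $\mathcal C_n$ is semiadditive, and so are the projections from it.

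Over $\widehat E_n^j$, taking the underlying local system and localizing at $K(n)$ is a semiadditive map, and it is natural in the ring \cite[\S\S4.2, 4.5]{BM}. By descent along $\Sph_{K(n)}\to E_n$ \cite[\S10.2]{Mat}, we obtain a semiadditive map $\mathcal C_n\to\mathrm{Sp}_{K(n)}^{(-)}$. The same holds at height $t$.

For $(A,\bG)\in\PDiv_t$, there is a parameterized left adjoint
\[
\Phi\colon\LocSys_{\bG\oplus(\QQ_p/\ZZ_p)^m}\longrightarrow\LocSys_\bG(L_p^m(-)),
\]
which is therefore semiadditive \cite[\S\S2.3.1, 4.4]{BM}. Its right adjoint is precomposition with $L_p^m$, which commutes with restriction of scalars. Passing to left adjoints shows that $\Phi$ is natural in $(A,\bG)$ with respect to base change. Taking limits, we obtain semiadditive maps
\[
\mathrm{Sp}_{K(n)}^{(-)}\longleftarrow\mathcal C_n\longrightarrow\mathcal C_t(L_p^m(-))\longrightarrow\mathrm{Sp}_{K(t)}^{L_p^m(-)}.
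\]
Over the point they are given by base change and localization, so they preserve the unit objects.

Now apply parameterized cohomology with integration \cite[\S\S3.2, 3.4]{BM} to the unit objects, and take mapping spectra out of the units. This gives the functor on spans and the two natural transformations. At $X=\mathrm{pt}$ these are the maps $\Sph_{K(n)}\leftarrow\Sph_{[n]}\to\Sph_{K(t)}$. The span $\mathrm{pt}\leftarrow X\to\mathrm{pt}$ sends $1$ to an element of $\pi_0\Sph_{[n]}$ whose two images are $|X|_{\Sph_{K(n)}}$ and $|L_p^mX|_{\Sph_{K(t)}}$. For $p>n$ the left-hand map is an isomorphism by Theorem \ref{main}, which proves the formula.
\end{proof}

\begin{warn}
We do not claim that $\Sph_{[n]}(X)\to\Sph_{K(n)}^X$ is an isomorphism for general $X$. Tempered cohomology involves nontrivial representations of $\GL_{n-t}(\ZZ_p)$ on the lower strata, and Proposition \ref{weights} does not apply to them.
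\end{warn}

\end{document}
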